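\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Fill}{\operatorname{Fill}}

\begin{document}

\title{Upper curvature bounds for Riemannian polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give necessary and sufficient conditions for a compact polyhedron, glued from
smooth Riemannian simplices of arbitrary dimensions, to have curvature at most
$\kappa$ in the sense of Alexandrov. This contains Gromov's link condition and the
theorems of Alexander--Berg--Bishop and of Kosovski\u{\i} for compact spaces. The proof
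uses minimal discs and the isoperimetric characterization of upper curvature bounds.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
A \emph{Riemannian polyhedron} is a finite connected simplicial complex $P$ in which
every closed simplex $\sigma$ carries a smooth Riemannian metric $g_\sigma$, in such a
way that these metrics agree on common faces. The induced length metric turns $P$ into
a compact geodesic space. We determine when this space has curvature $\le\kappa$, that
is, when it is locally $\CAT(\kappa)$.

Let $x$ be an interior point of a face $F$. The vectors at $x$ which are orthogonal to
$F$ and point into some simplex $\sigma\supset F$ form a piecewise Euclidean cone $N_x$,
the \emph{normal cone}. Every vector $v$ tangent to $F$ at $x$ defines a piecewise linear
function
$$h_v:N_x\to\R,\qquad h_v(\xi)=-\langle \II_F^\sigma(v,v),\xi\rangle .$$
Here $\xi$ points into $\sigma$, and $\II_F^\sigma$ is the second fundamental form of $F$
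in $\sigma$. For unit $v$, the number $h_v(\xi)$ is the rate at which a curve in $F$ with
direction $v$ is stretched when it is pushed towards $\xi$. We call a $2$-plane $\Pi$
tangent to $F$ at $x$ \emph{taut} if $h_v(\xi)>0$ for all non-zero $v\in\Pi$ and all
non-zero $\xi\in N_x$. In a maximal face all planes are taut. We write $K_F$ for the
sectional curvature of $F$.

\begin{thm}\label{main}
Let $P$ be a Riemannian polyhedron and $\kappa\in\R$. Then $P$ has curvature $\le\kappa$
if and only if the following conditions hold at every interior point $x$ of every face $F$.
\begin{enumerate}
\item The cone $N_x$ is $\CAT(0)$.
\item The function $h_v$ is convex on $N_x$, for every $v$ tangent to $F$.
\item $K_F(\Pi)\le\kappa$ for every taut plane $\Pi$.
\end{enumerate}
\end{thm}

In particular, $P$ has some upper curvature bound if and only if (1) and (2) hold, and
then the optimal bound can be read off from (3).

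Such a criterion has been known in four situations. If the simplices have constant
curvature $\kappa$ and totally geodesic faces, only (1) remains, and this is Gromov's link
condition, \cite{Gr87}, \cite[Chapter II.5]{BH}. For a Riemannian manifold with smooth
boundary only (3) remains, and this is the theorem of Alexander, Berg and Bishop
\cite{ABB}. Kosovski\u{\i} treated several manifolds glued along a common smooth boundary,
\cite{Ko1}, \cite{Ko2}. There (2) says that the sum of any two second fundamental forms is
negative semi-definite. Finally, the two-dimensional case is well understood, even for
non-smooth metrics, see \cite{BBr}, \cite{BBu}. To our knowledge, the general case has
remained open in every dimension $\ge3$.

The new feature is the presence of curved singular faces of codimension at least two.
Geodesics may enter and leave such faces infinitely often. Moreover, condition (1) is
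not stable under perturbations, which obstructs an approximation by polyhedra of
constant curvature.

\subsection{Main idea}
We follow the idea of Lytchak and Wenger \cite{LW} that an upper curvature bound of a
space can be tested on its minimal discs, and that the curvature of a minimal disc is
expressed by mean value inequalities for its conformal factor. In \cite{LW} these
inequalities come from a sharp isoperimetric inequality which is assumed to hold. Here
we derive them, one point at a time, from conditions (1)--(3). This requires neither
control of the geodesics of $P$ nor uniformity of the second order error terms.

\begin{thm}\label{disc}
Let $P$ satisfy conditions (1)--(3). Let $u:D\to P$ be a minimal disc and let $f$ be the
square of its conformal factor. Then $u$ is locally Lipschitz and $f$ has a locally
bounded, upper semi-continuous representative. For this representative and every smooth
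Jordan domain $J\Subset D$ we have
\begin{equation}\label{bol}
\Big(\int_{\partial J}\sqrt f\Big)^2\ \ge\ 4\pi\int_Jf-\kappa\Big(\int_Jf\Big)^2 .
\end{equation}
\end{thm}

Theorem \ref{disc} does not apply to the boundary curve of the disc. We get around this by
attaching to the curve a thin collar which preserves (1)--(3). The outcome is the sharp
isoperimetric inequality for short curves in $P$, and the main theorem of \cite{LW} then
gives the ``if part'' of Theorem \ref{main}.

\subsection{Main steps}
Theorem \ref{disc} reduces to the inequality $\Delta f\ge-2\kappa f^2$. We compare $f(z)$
with the mean value of $f$ over the ball $B(z,r)$. Each of the three conditions enters at
its own order in $r$.

Condition (1) implies that the mean values converge and that all blow-ups of $u$ at
points with $f(z)>0$ are flat planes. Condition (2) implies that the mean value is at
least $f(z)-o(r)$. If the blow-ups are tangent to the face containing $u(z)$, the error
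improves to $O(r^2)$, and at almost all such points condition (3) provides the sharp
constant. The remaining points lie on countably many Lipschitz graphs. On a set of this
size an error $o(r)$ cannot carry positive curvature, by a maximum principle.

\subsection{Two special cases}
If all faces are totally geodesic then $h=0$. Thus the link condition does not need
constant curvature:

\begin{cor}
Let $P$ be a Riemannian polyhedron whose simplices have sectional curvature $\le\kappa$ and
totally geodesic faces. Then $P$ has curvature $\le\kappa$ if and only if all normal cones
are $\CAT(0)$.
\end{cor}

For manifolds with corners, conditions (1) and (2) hold automatically. The following
consequence is proved in Subsection \ref{corners}.

\begin{cor}\label{corcorner}
Let $M$ be a compact, smoothly triangulated Riemannian manifold with corners, of sectional
curvature $\le\kappa$. Assume that the boundary hypersurfaces meet at angles $\ge\frac\pi2$
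and that each of them has, at every point, at most one negative principal curvature with
respect to the inner normal. Then $M$ has curvature $\le\kappa$.
\end{cor}

\subsection{Structure of the paper and comments}
Part I discusses conditions (1)--(3) and proves that they are necessary. Part II reduces
their sufficiency to Theorem \ref{disc} and then proves this theorem.

\begin{rem}
We only treat finite complexes, and thereby their coverings. Condition (1) means that the
links are $\CAT(1)$. We have nothing to add on how to verify it.
\end{rem}

\begin{rem}
The theorem of \cite{LW} was used to verify curvature bounds before, for conformal changes
in \cite{LS}. The discs cut along a chord in Lemma \ref{flat} are taken from
\cite[Section 15]{LW}. The passage from $f$ to $\log f$ goes back to Beckenbach and Rad\'o
\cite{BR}. Attaching a collar to the boundary curve appears in \cite{St} and \cite{Cr}.
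Monotonicity formulas, and the splitting of a harmonic map into a smooth and a conical
component, are familiar from \cite{GS} and \cite{DM}, where the curvature bound of the
target is a hypothesis. Lemma \ref{priv} is a variant of the classical theorem of Blaschke
and Privalov.
\end{rem}

\bigskip
\centerline{\bf Part I. The three conditions.}

\section{Basics on Riemannian polyhedra}

\subsection{Notation}
We refer to \cite{BH} for $\CAT(\kappa)$ spaces. The open unit disc in $\R^2$ is denoted by
$D$, length by $\ell$, and mean values by $\fint$. The letter $C$ stands for constants which
may change from line to line. For a closed Lipschitz curve $\gamma$, let $\Fill(\gamma)$ be
the infimum of the areas of Lipschitz discs bounded by $\gamma$. It does not depend on the
parametrization, cf.\ \cite[Lemma 3.6]{LWY}.

We realize $P$ as a subcomplex of the standard simplex in some $\R^m$. The distance $d$ is
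the infimum of the lengths of polygonal paths, and it is biLipschitz to the Euclidean one.
Faces are closed, and $TF$ is the linear space parallel to a face $F$. The derivative of a
Lipschitz or Sobolev map into $P\subset\R^m$ takes values in $TF$ almost everywhere on the
preimage of $F$. Length, area and the energy density $|\nabla u|^2$ are given by the usual
formulas in terms of the metrics $g_\sigma$.

\subsection{Cones}
Let $F$ be a face and let $x\in F$ be any point, possibly on the boundary of $F$. For
$\sigma\supset F$ equip the wedge $TF+\R_+(\sigma-x)$ with the constant metric
$g_\sigma(x)$. We denote the union of these wedges, with its length metric, by $T^F_xP$.
As a set it does not depend on $x$. It splits isometrically as
$$T^F_xP=TF\times N^F_x ,$$
where $N_x^F$ consists of the vectors orthogonal to $TF$. The functions
$h_v=h^F_v$ on $N^F_x$ and taut planes are defined as in the introduction. If $x$ is an
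interior point of $F$, then $N^F_x=N_x$ and $T^F_xP$ is the tangent cone $T_xP$.

Write $\dot g(\eta)$ for the derivative of $g_\sigma$ at $x$ in the direction $\eta$, taken
in affine coordinates. Regard $v\in TF$ as a constant vector field and set
\begin{equation}\label{H}
H_v(\eta)=-\langle\nabla_vv,\eta\rangle
=\tfrac12\,\dot g(\eta)(v,v)-\dot g(v)(v,\eta),\qquad \eta\in T^F_xP .
\end{equation}
This does not depend on the wedge in which $\eta$ is considered. The function $H_v$ is the
sum of a linear function on $TF$ and of $h_v$. Hence it is convex if and only if $h_v$ is.

\begin{lem}\label{chart}
There is a constant $C$ such that for all $p\in P$ and all $r<1/C$ the following holds.
The ball $B(p,r)$ admits a $(1+Cr)$-biLipschitz embedding into some tangent cone $T_xP$,
whose image contains the $\frac r2$-ball around the image of $p$.
\end{lem}

\begin{proof}
Let $L$ be a Lipschitz constant of the barycentric coordinates. Let $F$ be spanned by the
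vertices whose coordinates at $p$ exceed $4Lr$. Deleting the other coordinates of $p$ and
normalizing, we get an interior point $x$ of $F$ with $d(x,p)\le Cr$. The closed $4r$-ball
around $p$ lies in the open star of $F$, which is identified with an open subset of $T_xP$
by $q\mapsto q-x$. On this ball lengths change by a factor of at most $1+Cr$. In both
metrics, shortest curves between points of $B(p,r)$ stay in the ball.
\end{proof}

In a $\CAT(0)$ space one has $\Fill(\gamma)\le\ell^2(\gamma)/4\pi$, see
\cite[Lemma 3.2]{LW}, and balls are convex. Thus condition (1) implies, for all
sufficiently short closed curves in $P$,
\begin{equation}\label{iso0}
\Fill(\gamma)\le\big(1+C\ell(\gamma)\big)\cdot\frac{\ell^2(\gamma)}{4\pi}.
\end{equation}
We also need the following version of Wirtinger's inequality, cf.\ \cite{Gr01}.

\begin{lem}\label{cone}
Let $B$ be a closed ball in a $\CAT(0)$ cone $T_xP$, and let $\gamma\in W^{1,2}(S^1,B)$.
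Then some $p\in B$ satisfies $\int d^2(p,\gamma)\,d\theta\le\int|\gamma'|^2\,d\theta$. Let
$c:\bar D\to B$ map each radius with constant speed onto the geodesic from $p$ to
$\gamma(\theta)$. In polar coordinates $(t,\theta)$ we have
$$|\partial_tc|=d(p,\gamma),\qquad|\partial_\theta c|\le t|\gamma'|,\qquad
\int_D|\nabla c|^2\le\int_{S^1}|\gamma'|^2 .$$
\end{lem}

\begin{proof}
By Reshetnyak's majorization theorem \cite{Re}, $\gamma=\Phi\circ\bar\gamma$, where
$\bar\gamma$ bounds a planar convex set, $|\bar\gamma'|=|\gamma'|$, and $\Phi$ is a
$1$-Lipschitz map from this set to $B$. Let $p$ be the image of the mean value of
$\bar\gamma$ and apply the classical Wirtinger inequality to $\bar\gamma$. The bound on
$\partial_\theta c$ follows from triangle comparison. Hence the energy of $c$ is at most
$\frac12\int(d^2(p,\gamma)+|\gamma'|^2)$.
\end{proof}

\subsection{Fermi coordinates}
Let $x$ be an interior point of $F$, and let $\exp$ be the exponential map of $F$ at $x$.
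For $y\in TF$ and $\xi\in N_x$, let $\pi_y(\xi)$ be the component of $\xi$ orthogonal to $TF$
with respect to the metric at $\exp(y)$. The map $(y,\xi)\mapsto\exp(y)+\pi_y(\xi)$
identifies a neighborhood of the origin in $TF\times N_x$ with a neighborhood of $x$ in $P$.
It is a diffeomorphism on each wedge. There the metric takes the form
\begin{equation}\label{fermi}
g=g_F(y)(dy,dy)+2h(\xi)(dy,dy)+|d\xi|^2+\mathcal E .
\end{equation}
Here $g_F$ is the metric of $F$ in normal coordinates and $h(\xi)$ is the quadratic form
$v\mapsto h_v(\xi)$. The error $\mathcal E$ is smooth on each wedge, and
\begin{equation}\label{error}
\mathcal E=O\big(|\xi|(|y|+|\xi|)\big)\,dy^2+O(|\xi|)\,dy\,d\xi+O(|y|+|\xi|)\,d\xi^2 .
\end{equation}
Indeed, the mixed terms vanish along $F$ by construction, and the term $2h$ is given by
the first variation formula.

\section{Consequences of the conditions}
In this section we assume that $P$ satisfies (1)--(3), except in Subsection \ref{corners}.

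\subsection{Boundary points and subdivisions}

\begin{lem}\label{closed}
Conditions (1)--(3) hold for $N^F_x$ at all points $x$ of the closed face $F$.
\end{lem}

\begin{proof}
Approximate $x$ by interior points $x_j$ of $F$. The metrics of $T^F_{x_j}P$ converge to
that of $T^F_xP$ with biLipschitz constants tending to $1$. So the limit is $\CAT(0)$ and
midpoints converge to midpoints. The functions $H_v$ converge as well, so the limit is
convex. Finally, a plane which is taut at $x$ is taut at $x_j$ for large $j$.
\end{proof}

Let $S\subset F$ be faces, $x\in S$ and $v\in TS$. We have
$\II_S^\sigma=\II_S^F+\II_F^\sigma$ for $\sigma\supset F$. Hence, for $\eta\in TF$
orthogonal to $TS$ and $\xi\in N^F_x$,
\begin{equation}\label{split}
h^S_v(\eta+\xi)=-\langle\II^F_S(v,v),\eta\rangle+h^F_v(\xi),
\end{equation}
whenever $\eta+\xi\in N^S_x$.

\begin{lem}\label{subdiv}
Every subdivision of $P$ satisfies (1)--(3).
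\end{lem}

\begin{proof}
Let $x$ be an interior point of a new face $S$ and of an old face $F$. The new normal cone
is $(TF\ominus TS)\times N_x^F$, and \eqref{split} holds on it. This gives (1) and (2). If
$\dim S<\dim F$ there are no taut planes, as $h^S_v$ is odd in $\eta$. Otherwise (3) is
unchanged.
\end{proof}

\subsection{The Gauss equation}
The tangent planes of a minimal disc need not be taut. They will turn out to satisfy
assumption (b) of the next lemma.

\begin{lem}\label{gauss}
Let $S$ be a face, $x\in S$, and let $v,w$ be an orthonormal basis of a plane
$\Pi\subset TS$ at $x$. Then $K_S(\Pi)\le\kappa$ in each of the following cases.
\begin{enumerate}
\item[(a)] $h_v\ge0$ on $N^S_x$.
\item[(b)] $h_v+h_w\ge0$ on $N^S_x$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s\in\{0,1\}$ and suppose that $\xi_0$ minimizes $h_v(\xi)+\frac s2|\xi|^2$ on $N^S_x$.
Let $F\supset S$ be the smallest face whose wedge contains $\xi_0$. We may vary $\xi_0$ by
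small vectors in $TF\ominus TS$ and in $N^F_x$. By \eqref{split},
$$\II^F_S(v,v)=s\,\xi_0\qquad\text{and}\qquad h^F_v\ge0 .$$
The Gauss equation for $S\subset F$ now gives
\begin{equation}\label{ge}
K_S(\Pi)\le K_F(\Pi)+\langle s\,\xi_0,\II^F_S(w,w)\rangle=K_F(\Pi)-s\,h_w(\xi_0).
\end{equation}

We prove (a) by downward induction on $\dim S$. If $\Pi$ is taut, in particular if $S$ is
maximal, we apply Lemma \ref{closed}. Otherwise the continuous function
$v'\mapsto\min_{|\xi|=1}h_{v'}(\xi)$ has a zero on the unit circle of $\Pi$. After rotating
the basis we may assume that this zero is $v$. Then we can take $s=0$ and $\xi_0\ne0$, so
$F\ne S$. By induction $K_F(\Pi)\le\kappa$, and \eqref{ge} proves (a).

For (b) take $s=1$. A minimizer exists since $h_v$ grows at most linearly. We have
$K_F(\Pi)\le\kappa$ by (a), and $h_w(\xi_0)\ge-h_v(\xi_0)=|\xi_0|^2$. Again \eqref{ge} applies.
\end{proof}

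\subsection{Manifolds with corners}\label{corners}
We deduce Corollary \ref{corcorner} from Theorem \ref{main}. As in Lemma \ref{subdiv}, it is
enough to check (1)--(3) on the strata of $M$. In the interior this is the assumption on
the sectional curvature. Let $S$ be a stratum along which boundary hypersurfaces with inner
unit normals $n_1,\dots,n_k$ meet. Its normal cone is the convex Euclidean cone
$\{\langle\xi,n_i\rangle\ge0\}$, and $h_v$ is linear. So (1) and (2) hold. If $\Pi$ were taut,
then for every non-zero $v\in\Pi$ we would have $-\II^M_S(v,v)=\sum\mu_in_i$ with all
$\mu_i>0$. The assumption on the angles means that $\langle n_i,n_j\rangle\ge0$. Thus
$\langle\II^M_S(v,v),n_1\rangle<0$ on $\Pi\setminus\{0\}$, and the first hypersurface would have
two negative principal curvatures. Hence there are no taut planes. \qed

\section{Necessity of the conditions}
Assume that $P$ has curvature $\le\kappa$, and let $x$ be an interior point of a face $F$.
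The cone $T_xP$ is a limit of rescalings of $P$, hence $\CAT(0)$. This proves (1).

For the other two conditions we use Fermi coordinates. Let $b$ be a smooth function on a
neighborhood of $x$ in $F$ with $|\nabla b|=1$. Extend it by $b(y,\xi)=b(y)$. Inverting
\eqref{fermi} we get, on each wedge and with a constant independent of $b$,
\begin{equation}\label{calib}
|db|=1-h_{\nabla b(y)}(\xi)+O\big(|\xi|(|y|+|\xi|)\big).
\end{equation}

\subsection{Condition (2)}
Let $v\in TF$ be a unit vector and choose $b$ with $b(tv)=t$. Let $\xi$ be the midpoint of
$\xi_0,\xi_1\in N_x$. For $|t|\le T$ and $\epsilon\ll T$ consider the curves
$c_i(t)=(tv,\epsilon\xi_i)$, and let $c(t)$ be the midpoint of $c_0(t)$ and $c_1(t)$ in $P$.
By \eqref{fermi} and triangle comparison,
$$|c_i'|=1+\epsilon h_v(\xi_i)+O(\epsilon T),\qquad
|c'|\le(1+C\epsilon^2)\cdot\frac{|c_0'|+|c_1'|}2 .$$
Blow up by the factor $1/\epsilon$ at $(tv,0)$. The limit is a product of $TF$ and a normal
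cone, and midpoints in it are unique. Therefore, for fixed $T$, the $y$-coordinate of
$c(\pm T)$ is $\pm Tv+o(\epsilon)$. Moreover, the $\xi$-coordinate of $c(t)$, divided by
$\epsilon$, tends to $\xi$ as $(t,\epsilon)\to0$. Using \eqref{calib} we find
$$2T-o(\epsilon)\le\int_{-T}^T|db|\,|c'|\le
2T+2T\epsilon\Big(\frac{h_v(\xi_0)+h_v(\xi_1)}2-h_v(\xi)+\alpha(T)\Big),$$
where $\alpha(T)\to0$ as $T\to0$. Letting first $\epsilon$ and then $T$ go to $0$ shows that
$h_v$ is convex.

\subsection{Condition (3)}
Let $\Pi$ be taut. There are $c_0>0$ and a neighborhood $V$ of the unit circle of $\Pi$ in $TF$
such that $h_v(\xi)\ge c_0|\xi|$ for $v\in V$. Let $p,q\in\exp(\Pi)$ be distinct points close
to $x$. Extend the geodesic of $F$ from $q$ to $p$ by a small fixed length, and let $b$ be the
distance in $F$ from its new endpoint. Then $\nabla b\in V$ on a neighborhood of $x$ which
does not depend on $p,q$. By \eqref{calib}, $|db|\le1$ on a fixed neighborhood of $x$ in $P$.
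Hence $d(p,q)\ge b(q)-b(p)=d_F(p,q)$.

So $d=d_F$ on $\exp(\Pi)$ near $x$. For an orthonormal basis $v,w$ of $\Pi$, the curves
$\exp(tv)$ and $\exp(tw)$ are therefore geodesics of $P$ which enclose the angle $\frac\pi2$.
The square of the distance between their points with parameter $t$ is
$2t^2-\frac13K_F(\Pi)t^4+o(t^4)$. By angle comparison it is at least
$2t^2-\frac13\kappa t^4+o(t^4)$. Thus $K_F(\Pi)\le\kappa$.

\bigskip
\centerline{\bf Part II. Minimal discs in polyhedra.}

\section{Reduction to Theorem \ref{disc}}
From now on $P$ satisfies conditions (1)--(3).

\subsection{Minimal discs}
Let $\Omega\subset\R^2$ be a domain. A map $u\in W^{1,2}_{loc}(\Omega,P)$ is conformal if
$u^*g=f\,|dz|^2$ almost everywhere. Then $f$ is the area density of $u$ and
$|\nabla u|^2=2f$. We call $u$ \emph{minimal} if it is continuous and conformal, and if on every
Lipschitz Jordan domain $J\Subset\Omega$ it has least area among Sobolev maps with the same
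trace. Since the energy of any map is at least twice its area, $u$ then has least energy
on $J$ as well. Minimality is preserved under conformal changes of the variable. For
$\Omega=D$ we speak of a minimal disc.

We use two results of Lytchak and Wenger. The first one is the solution of the Plateau
problem, \cite[Theorem 1.4 and Corollary 11.5]{LWP}. Its hypotheses hold because $P$ is
compact, has Euclidean tangent norms and satisfies \eqref{iso0}.

\begin{thm}\label{plateau}
Let $\Gamma\subset P$ be a Jordan curve which bounds a Lipschitz disc. Among all maps in
$W^{1,2}(D,P)$ whose trace parametrizes $\Gamma$ weakly monotonically, there is one of least
area which is conformal and continuous on $\bar D$. In particular, it is a minimal disc.
\end{thm}

Set $R_\kappa=2\pi/\sqrt\kappa$ for $\kappa>0$ and $R_\kappa=\infty$ otherwise. For
$l<R_\kappa$, let $\delta_\kappa(l)$ be the smallest non-negative solution $A$ of
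$l^2=4\pi A-\kappa A^2$. This is the Dehn function of the model surface of curvature $\kappa$.
It is increasing and convex and vanishes at $0$, so it is superadditive. The second result
is \cite[Theorem 1.4]{LW}, see also \cite{SW}.

\begin{thm}\label{LW}
A proper geodesic space is $\CAT(\kappa)$ if and only if
$\Fill(\gamma)\le\delta_\kappa(\ell(\gamma))$ for all closed Lipschitz curves $\gamma$ of length
less than $R_\kappa$.
\end{thm}

\subsection{Attaching a collar}
Let $\Gamma\subset P$ be a polygonal Jordan curve. By Lemma \ref{subdiv} we may assume that
it consists of edges. Fix a large $\Lambda$ and a small $\epsilon>0$. To every edge $e$ of
$\Gamma$, with arclength element $ds$, attach the rectangle $e\times[0,\epsilon]$ with the
metric $\exp(2\Lambda t)\,ds^2+dt^2$. Equip the triangle $\{a,b\ge0,\ a+b\le\epsilon\}$ with the
metric of curvature $-\Lambda^2$ for which $(a,b)$ are normal coordinates. At every vertex of
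$\Gamma$ insert two such triangles between the adjacent rectangles, with their right angles
at the vertex. The new cells form an annulus $Q$ bounded by $\Gamma$ and by a Jordan curve
$\Gamma'$. After cutting the rectangles along diagonals, $P'=P\cup Q$ is a Riemannian
polyhedron.

\begin{lem}
If $\Lambda$ is large, then $P'$ satisfies (1)--(3) for all $\epsilon$.
\end{lem}

\begin{proof}
The new cells have curvature $-\Lambda^2\le\kappa$, and they are glued to each other along
geodesics. Along $\Gamma'$ the normal cones are rays or cones over intervals. So only the
points of $\Gamma$ need attention.

At an interior point of an edge, a ray is attached to the tip of $N_x$. This preserves (1).
For unit $v$, the function $h_v$ has slope $\Lambda$ on this ray. It remains convex once
$h_v\ge-\Lambda|\xi|$ on $N_x$, and by compactness one $\Lambda$ works for all $x$.

At a vertex, an arc of length $2\pi$ is attached to the link at two points. The new link is
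compact, locally $\CAT(1)$ and has no closed geodesics shorter than $2\pi$. Hence it is
$\CAT(1)$, by \cite[II.4.16]{BH}.
\end{proof}

\subsection{The isoperimetric inequality}

\begin{prop}\label{sharp}
Assume Theorem \ref{disc}. Then there is $l_0\in(0,R_\kappa)$ such that
$\Fill(\gamma)\le\delta_\kappa(\ell(\gamma))$ for all closed Lipschitz curves in $P$ shorter
than $l_0$.
\end{prop}

\begin{proof}
Choose $l_0$ so small that these curves satisfy \eqref{iso0} and
$\kappa\Fill(\gamma)<\pi$. We first treat a polygonal Jordan curve $\Gamma$ of length $l<l_0$.
Let $u$ be the minimal disc in $P'$ spanning $\Gamma'$ given by Theorem \ref{plateau}. With
$\Fill$ taken in $P$, we have
\begin{equation}\label{up}
\Area(u)\le\Fill(\Gamma)+\mathcal H^2(Q).
\end{equation}
In particular $\kappa\Area(u)<2\pi$ if $\epsilon$ is small.

Define a $1$-Lipschitz function $\tau$ on $P'$ to be $0$ on $P$, the coordinate $t$ on the
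rectangles, and the distance from the apex on the triangles. Then $\tau>\frac\epsilon2$ on
$\Gamma'$. There is a Lipschitz retraction $P'\to P$ which sends $Q$ onto $\Gamma$. Compose it
with the restriction of $u$ to a slightly smaller concentric disc. We get a Lipschitz disc
in $P$ whose boundary runs in $\Gamma$ with degree $\pm1$. Homotopies inside $\Gamma$ have no
area, so
\begin{equation}\label{low}
\Fill(\Gamma)\le\int_{\{\tau\circ u=0\}}f .
\end{equation}
Collapsing $P$ to a point turns $P'$ into a disc bounded by $\Gamma'$. Hence $u$ covers
$Q\setminus\Gamma$. By the area formula, \eqref{up} and \eqref{low}, it covers almost every point
of $Q$ exactly once.

For $\delta<\frac\epsilon2$ put $\varphi=\min\{\tau\circ u,\delta\}$. This Lipschitz function equals
$\delta$ near $\partial D$, and
$$\int_D\sqrt f\,|\nabla\varphi|\le\int_{\{0<\varphi<\delta\}}f
=\mathcal H^2(\{0<\tau<\delta\})=l\delta+O(\delta^2).$$
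Mollify $\varphi$ to a smooth function $\psi$ which satisfies the same bound and
$|\psi-\varphi|<\delta^2$. By the co-area formula, $\psi$ has a regular value in
$(\delta^2,\delta-\delta^2)$ over whose level set the integral of $\sqrt f$ is at most
$l+O(\delta)$. This level set consists of finitely many smooth Jordan curves, and their Jordan
domains $J_i$ cover $\{\varphi=0\}$. From \eqref{low}, \eqref{bol} and $\kappa\Area(u)<2\pi$ we
obtain
$$\Fill(\Gamma)\le\sum_i\int_{J_i}f\le\sum_i\delta_\kappa\Big(\int_{\partial J_i}\sqrt f\Big)
\le\delta_\kappa(l+O(\delta)).$$
Now let $\delta\to0$.

Any closed polygonal curve is an edge path in some subdivision. Splitting it at repeated
vertices leaves Jordan curves and doubly traversed edges. So the inequality for it follows
from superadditivity. Finally, cut a closed Lipschitz curve into short arcs and replace these
by polygonal paths which are at most slightly longer. By \eqref{iso0}, this changes the
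filling area by an arbitrarily small amount.
\end{proof}

\subsection{Conclusion}

\begin{prop}
Theorem \ref{disc} implies that $P$ has curvature $\le\kappa$.
\end{prop}

\begin{proof}
Choose $\kappa'>\max\{\kappa,0\}$ with $R_{\kappa'}\le l_0$. Since
$\delta_\kappa\le\delta_{\kappa'}$, Proposition \ref{sharp} and Theorem \ref{LW} show that $P$ is
$\CAT(\kappa')$.

Let $X$ be the closed ball of a small radius $r$ around a point $x$. It is convex. Move every
point at distance $t\in[r,2r]$ from $x$ radially to distance $2r-t$, and send all more distant
points to $x$. By triangle comparison, this defines a $1$-Lipschitz retraction $P\to X$. So
Proposition \ref{sharp} holds in $X$. A curve in $X$ of length $l\in[l_0,R_\kappa)$ bounds its
geodesic cone with tip $x$, which has area at most $rl$. If $r\le\delta_\kappa(l_0)/l_0$, this is
at most $\delta_\kappa(l)$. By Theorem \ref{LW}, the ball $X$ is $\CAT(\kappa)$.
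\end{proof}

It remains to prove Theorem \ref{disc}.

\section{The conformal factor}
In the rest of the paper $u:\Omega\to P$ is a minimal map with area density $f$.

\subsection{Monotonicity}

\begin{lem}\label{mono}
The limit $f(z)=\lim_{r\to0}\fint_{B(z,r)}f$ exists at every point. It is locally bounded and
upper semi-continuous. The map $u$ is $(\sqrt{f(z)}+o(1))$-Lipschitz on $B(z,r)$ as $r\to0$.
\end{lem}

\begin{proof}
Put $A(r)=\int_{B(z,r)}f$. For almost all $r$ the curve $\gamma(\theta)=u(z+re^{i\theta})$
satisfies $\int|\gamma'|^2=rA'$. If $\gamma$ is short, then Lemmas \ref{chart} and \ref{cone} and
the minimality of energy give $2A\le(1+C\ell(\gamma))\,rA'$. Either $2A\le rA'$, or
$\ell^2(\gamma)\le2\pi rA'\le4\pi A$. In both cases
$$2A\le(1+C\sqrt A)\,rA',$$
as long as $A$ is smaller than a constant depending only on $P$. So
$A\exp(2C\sqrt A)/\pi r^2$ is non-decreasing for small $r$, locally uniformly in $z$. Its limit
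at $r=0$ is an infimum of continuous functions of $z$. The last claim follows from the
semi-continuity by integrating $\sqrt f$ along almost all segments.
\end{proof}

We use this representative of $f$ from now on.

\subsection{Blow-ups}\label{blow}
Until the end of Section \ref{second} we fix a point at which $f$ is positive. After
translating and rescaling the domain, this point is $0$ and $f(0)=1$. Put $x=u(0)$,
$B_r=B(0,r)$ and
$$u_r(z)=\frac{u(rz)-x}r\ \in T_xP .$$
Every sequence $r_j\to0$ has a subsequence along which $u_r$ converges locally uniformly to a
$1$-Lipschitz map $w:\R^2\to T_xP$. We call $w$ a blow-up.

\begin{lem}\label{flat}
Every blow-up $w$ is an isometric embedding. Moreover, $\R^2$ is divided into finitely many
sectors, each of which is mapped by $w$ linearly into one wedge of $T_xP$.
\end{lem}

\begin{proof}
On $B_r$ we have $f\le1+o(1)$ and $\fint f\to1$. Hence the area of $u_r$ on any bounded domain
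converges to the Euclidean area of that domain.

Assume that $d(w(p),w(q))=|p-q|-s$ with $s>0$. Take a round disc of large radius $R$ with
chord $[p,q]$, and let $J$ be the larger of the two pieces. It has area $\pi R^2-O(1)$ and
perimeter at most $2\pi R$. The geodesic between $u_r(p)$ and $u_r(q)$ splits $u_r|_{\partial J}$
into two closed curves. Up to errors which vanish as $r\to0$, their lengths are at most
$2\pi R-s$ and $2|p-q|$. Fill both curves using \eqref{iso0}. In the limit, the minimality of $u$
gives
$$\pi R^2-O(1)\le\frac{(2\pi R-s)^2+4|p-q|^2}{4\pi}=\pi R^2-sR+O(1).$$
This is false for large $R$.

Segments in a wedge are local geodesics of the $\CAT(0)$ space $T_xP$, hence the only geodesics
between their endpoints. So the preimage of each wedge is a closed convex cone on which $w$ is
linear.
\end{proof}

\section{The first order estimate}

\subsection{Formulation}
In this section we use condition (2) to prove:

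\begin{prop}\label{first}
We have $\fint_{B_r}f\ge f(0)-o(r)$ as $r\to0$.
\end{prop}

For a Lipschitz map $c:\bar D\to T_xP$ set
$$I(c)=\int_D\dot g(c)(\nabla c,\nabla c)-\int_{S^1}\dot g(c)(\partial_\theta c,\partial_\theta c).$$
Here and below, a bilinear form evaluated on two gradients is summed over the two partial
derivatives.

\subsection{Flat planes}

\begin{lem}\label{sign}
Every blow-up $w$ satisfies $I(w)\le0$.
\end{lem}

\begin{proof}
On each sector, $w$ is linear and $\dot g$ pulls back to a trilinear form
$G(a;b,c)=\dot g(dw\,a)(dw\,b,dw\,c)$. Let $\nu=e^{i\theta}$ and $\nu'=ie^{i\theta}$. Integration
in polar coordinates gives
$$3I(w)=\int_0^{2\pi}\big(G(\nu;\nu,\nu)-2G(\nu;\nu',\nu')\big)\,d\theta .$$
Since $\nu''=-\nu$, the integrand is, on each sector, the derivative of
$$k(\theta)=G(\nu';\nu,\nu)-2G(\nu;\nu,\nu').$$
Thus $-3I(w)$ is the sum of the jumps $k(\theta+)-k(\theta-)$ over the rays between the sectors.

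Fix such a ray and put $v=w(\nu)$. Let $F\ni x$ be the smallest face whose wedge contains $v$.
Near $v$, the cone $T_xP$ coincides with $v+T^F_xP$. Let $\eta^\pm\in T^F_xP$ be the one-sided
derivatives of $w$ at $\nu$ in the directions $\pm\nu'$. By \eqref{H}, the jump equals
$2H_v(\eta^+)+2H_v(\eta^-)$. The curve $t\mapsto w(\nu+t\nu')$ is a geodesic, so $0$ is the
midpoint of $\eta^+$ and $\eta^-$. By Lemma \ref{closed} the function $H_v$ is convex on $T^F_xP$.
Hence the jump is non-negative.
\end{proof}

\subsection{Convergence of derivatives}

\begin{lem}\label{strong}
Let $\alpha$ be a segment or a circle around $0$ in $\R^2$, parametrized by arclength. Let
$\gamma_j$ be $(1+o(1))$-Lipschitz curves in $T_xP$ which converge uniformly to
$\gamma=w\circ\alpha$. Then $\gamma_j'\to\gamma'$ in $L^2$, as functions with values in $\R^m$.
\end{lem}

\begin{proof}
Outside finitely many parameters, $\gamma$ is locally a smooth curve in the relative interior of
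the wedge of a face $F$. There $T_xP$ is locally the product $TF\times N^F_x$, and we write
$\gamma_j=(y_j,\xi_j)$. The derivatives $y_j'$ converge weakly to $\gamma'$, which has norm $1$,
while $|y_j'|^2+|\xi_j'|^2\le1+o(1)$. Hence $y_j'\to\gamma'$ and $\xi_j'\to0$ in $L^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{first}]
Let $\gamma_r=u_r|_{S^1}$. Let $c_r$ be the cone over $\gamma_r$ given by Lemma \ref{cone} in the
ball of radius $2$ of $T_xP$, and let $p_r$ be its tip. On this ball the rescaled metric of $P$ is
$g(x)+r\dot g+O(r^2)$. Put $A(r)=\int_{B_r}f$. We compare the energy of $u_r$ with that of $c_r$
and obtain, for almost all $r$,
\begin{equation}\label{comp}
\frac{2A(r)}{r^2}\le\frac{A'(r)}r+r\,I(c_r)+O(r^2).
\end{equation}
We claim that $\limsup_{r\to0}I(c_r)\le0$. Take a sequence of radii along which $u_r\to w$ and
$p_r\to p$. Then $\int_{S^1}d^2(p,w)\le2\pi$. On the other hand, the $\CAT(0)$ inequality gives
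$$d^2(p,w(\nu))+d^2(p,w(-\nu))\ge2+2d^2(p,0).$$
So $p=0$, and $c_r$ converges uniformly to $w|_{\bar D}$. Lemma \ref{strong} applies to the
restrictions of $c_r$ to all radii and to all concentric circles. Thus
$\nabla c_r\to\nabla w$ in $L^2(D)$ and $\gamma_r'\to\partial_\theta w$ in $L^2(S^1)$. The function
$\dot g(q)(\eta,\eta)$ is continuous on the closed set of pairs for which $q$ lies in a wedge and
$\eta$ is parallel to that wedge. Hence $I(c_r)\to I(w)$, and Lemma \ref{sign} proves the claim.

Now \eqref{comp} reads $(A/r^2)'\ge-o(1)$, and we integrate.
\end{proof}

\section{The second order estimate}\label{second}

\subsection{Setting}
Let $F$ be the face which has $x$ as an interior point. In Fermi coordinates write
$u=(y,\xi)$ and $\rho=|\xi|$. These maps are Lipschitz and vanish at $0$. Set
$$m(r)=\fint_{B_r}\nabla y,\qquad e(r)=\fint_{B_r}|\nabla\xi|^2,\qquad
\bar e(r)=\sup_{s\le r}e(s),$$
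$$\vartheta(r)=\sup_{s\le r}\frac{|B_s\cap\{\rho>0\}|}{|B_s|},\qquad
\omega(r)=r\sqrt{\vartheta(r)\bar e(r)}+r\bar e(r).$$
Note that $\omega(r)=O(r)$. The gradient of $\xi$ vanishes almost everywhere on $\{\rho=0\}$. So
$\fint_{B_s}|\nabla\rho|\le\sqrt{\vartheta(r)\bar e(r)}$ for $s\le r$. We integrate along rays from
$0$ and sum over dyadic annuli to get
$$\fint_{B_s}\rho\le C\int_{B_s}\frac{|\nabla\rho|}{|z|}\le Cs\sqrt{\vartheta(r)\bar e(r)} .$$
Another dyadic summation gives
\begin{equation}\label{om}
\fint_{B_r}\rho+\int_{B_r}\Big(\frac\rho{|z|^2}+\frac{|\nabla\xi|^2}{|z|}\Big)\le C\omega(r).
\end{equation}

\subsection{Variations along the face}
Write $g_F(y)=|dy|^2+q(y)$. If $y$ and $v$ lie in a plane of sectional curvature $K$, then
\begin{equation}\label{q}
q(y)(v,v)=-\tfrac K3\,|v\wedge y|^2+O(|y|^3|v|^2).
\end{equation}
Let $\phi:\bar B_r\to TF$ be Lipschitz and vanish on the boundary. The maps $(y+t\phi,\xi)$ are
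competitors for $u$, for both signs of $t$. We differentiate their energy using \eqref{fermi} and
\eqref{error}:
\begin{equation}\label{EL}
\int_{B_r}\big(2\,\nabla y\cdot\nabla\phi+\mathcal Q(\phi)\big)
=O\Big(\int_{B_r}\rho\,|\nabla\phi|+(\rho+|\nabla\xi|^2)\,|\phi|\Big),
\end{equation}
where $\mathcal Q(\phi)=2q(y)(\nabla y,\nabla\phi)+(\partial_\phi q)(y)(\nabla y,\nabla y)$.

For a linear map $L:\R^2\to TF$ and $s<r$, take
$$\phi(z)=\big(\max\{|z|,s\}^{-2}-r^{-2}\big)\,Lz .$$
Then $|\phi|\le C/|z|$ and $|\nabla\phi|\le C/|z|^2$, so $\mathcal Q(\phi)$ is bounded independently
of $s$ and $r$. The map $\phi$ is harmonic off the circle $|z|=s$, and Green's formula yields
$\int\nabla y\cdot\nabla\phi=2\pi\langle L,m(s)-m(r)\rangle$. By \eqref{EL} and \eqref{om},
\begin{equation}\label{mm}
4\pi\,\langle L,m(r)-m(s)\rangle=\int_{B_r}\mathcal Q(\phi)+O(\omega(r)).
\end{equation}
The right hand side is $O(r)$. So the limit $M=\lim_{r\to0}m(r)$ exists.

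Let $w=(w_1,w_2):\R^2\to TF\times N_x$ be any blow-up. Since $w$ sends lines to geodesics, $w_1$ is
linear. Therefore
\begin{equation}\label{w2}
w_1=M\qquad\text{and}\qquad|w_2(z)|^2=|z|^2-|Mz|^2 .
\end{equation}
We call the point $0$ \emph{tangential} if $M$ is an isometric embedding, and \emph{transversal}
otherwise. In this way all points of $\Omega$ with $f>0$ are divided into two classes.

\begin{lem}\label{graphs}
The transversal points lie on countably many Lipschitz graphs.
\end{lem}

\begin{proof}
Let $0$ be transversal. By \eqref{w2}, there is a closed double cone $V\subset\R^2$ with non-empty
interior such that $w_2\ne0$ on $V\setminus\{0\}$ for all blow-ups. Hence
$u^{-1}(F)\cap V\cap B_r=\{0\}$ for small $r$. So the set of transversal points mapped to the
interior of $F$ avoids, at each of its points, a truncated double cone with tip at that point.
Sort the points into countably many sets according to the direction, the aperture and the size of
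this cone, and split these sets into pieces of smaller diameter. Each piece lies on a Lipschitz
graph.
\end{proof}

\subsection{Tangential points}
Assume that $0$ is tangential. Let $\Pi$ be the image of $M$ and put $K=K_F(\Pi)$.

\begin{lem}\label{expand}
We have
$$\fint_{B_r}f\ \ge\ 1-\frac K4r^2+\frac{e(r)}2-C\omega(r)-o(r^2).$$
\end{lem}

\begin{proof}
By \eqref{fermi}, \eqref{error} and \eqref{om},
\begin{equation}\label{2f}
\fint_{B_r}2f=\fint_{B_r}|\nabla y|^2+\fint_{B_r}q(y)(\nabla y,\nabla y)+e(r)+O(\omega(r)).
\end{equation}
Thus $\limsup\fint|\nabla y|^2\le2=|M|^2$. Since $m(r)\to M$, it follows that
\begin{equation}\label{L2}
\fint_{B_r}|\nabla y-M|^2\to0 .
\end{equation}
In all terms involving $q$ we may therefore replace $y$ by $Mz$, at the cost of an error $o(r^2)$.
By \eqref{q}, the second term on the right of \eqref{2f} becomes
$-\frac K3\fint|z|^2=-\frac K6r^2$.

In \eqref{mm} take $L=M$ and let $s\to0$. Put $\psi=|z|^{-2}-r^{-2}$. The integrand
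$\mathcal Q(\phi)$ becomes the derivative at $t=0$ of $-\frac K3(1+t\psi)^4|z|^2$. Its integral is
$-\frac{4K}3\int_{B_r}\psi|z|^2=-\frac{2\pi}3Kr^2$. Hence
$$\fint_{B_r}|\nabla y|^2\ge|m(r)|^2\ge2+2\langle M,m(r)-M\rangle
\ge2-\frac K3r^2-C\omega(r)-o(r^2).$$
We insert both estimates into \eqref{2f}.
\end{proof}

\subsection{Variations off the face}

\begin{lem}\label{trace}
If $\vartheta(r)\to0$ and $e(r)=O(r^2)$, then $K\le\kappa$.
\end{lem}

\begin{proof}
For small $r$, the function $\rho$ vanishes on half of $B_r$. The Sobolev--Poincar\'e inequality
gives
$$\Big(\fint_{B_r}\rho^2\Big)^{1/2}\le Cr\fint_{B_r}|\nabla\rho|=o(r^2).$$
Fix smooth functions $\chi,\beta:D\to[0,1]$, where $\chi$ vanishes on $B_{1/2}$ and equals $1$ near
$\partial D$, and $\beta\not\equiv0$ is supported in $B_{1/2}$. For $\xi_0\in N_x$ and $t>0$, set
$\tilde\xi=tr^2\beta(z/r)\,\xi_0$ on $B_{r/2}$ and $\tilde\xi=\chi(z/r)\,\xi$ on the rest of $B_r$.

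We compare the mean energy densities of $(y,\tilde\xi)$ and of $u$ on $B_r$, using \eqref{fermi}.
For both maps the error $\mathcal E$ contributes $O(r^3)$. By the bound on $\rho$, the terms
$h(\xi)$ and $h(\chi\xi)$ contribute $o(r^2)$, and the cut-off increases the mean value of
$|\nabla\xi|^2$ by at most $o(r^2)$. Let $v_1,v_2$ be an orthonormal basis of $\Pi$. We divide by
$r^2$ and let $r\to0$. By minimality and \eqref{L2},
$$0\le2t\,\big(h_{v_1}(\xi_0)+h_{v_2}(\xi_0)\big)\fint_D\beta+t^2|\xi_0|^2\fint_D|\nabla\beta|^2 .$$
For $t\to0$ we get $h_{v_1}+h_{v_2}\ge0$. Now Lemma \ref{gauss} applies.
\end{proof}

\subsection{Conclusion}
Consider the upper Laplacian
$$\bar\Delta f(z)=\limsup_{r\to0}\ \frac8{r^2}\Big(\fint_{B(z,r)}f-f(z)\Big).$$

\begin{prop}\label{upper}
We have $\bar\Delta f>-\infty$ at all points which are not transversal, and
$\bar\Delta f\ge-2\kappa f^2$ almost everywhere.
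\end{prop}

\begin{proof}
At the zeros of $f$ we have $\bar\Delta f\ge0$. Let $0$ be tangential, normalized as above. Call a
radius $r$ good if $e(r)\ge\frac12\bar e(r)$. For each $r_0$ there is some $r\le r_0$ with
$e(r)\ge\frac12\bar e(r_0)$, and this $r$ is good. For small good radii, Lemma \ref{expand} and
Young's inequality give
\begin{equation}\label{good}
\fint_{B_r}f-1\ \ge\ -\frac K4r^2+\frac{\bar e(r)}8-C\vartheta(r)r^2-o(r^2).
\end{equation}
Since $\vartheta\le1$, the first claim follows.

The transversal points form a null set by Lemma \ref{graphs}. By Lebesgue's density theorem,
applied to the preimages of the faces, $\vartheta(r)\to0$ at almost all tangential points. Consider
such a point. If $e(r)/r^2$ is unbounded as $r\to0$, then it is unbounded along good radii, and
\eqref{good} gives $\bar\Delta f(0)=\infty$. Otherwise \eqref{good} and Lemma \ref{trace} give
$\bar\Delta f(0)\ge-2K\ge-2\kappa$. Undoing the normalization yields the second claim.
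\end{proof}

\section{Final steps}

\subsection{A maximum principle}

\begin{lem}\label{priv}
We have $\Delta f\ge-2\kappa f^2$ in the sense of distributions.
\end{lem}

\begin{proof}
Fix a disc $B\Subset\Omega$. Let $W$ be the logarithmic potential of the bounded function
$2\kappa f^2$ on $B$. It is continuous, and its mean value over $B(z,r)$ is $W(z)+O(r^2)$. At Lebesgue
points of $f^2$ this mean value is $W(z)+\frac\kappa4f^2(z)r^2+o(r^2)$. By Proposition \ref{upper},
$\bar\Delta(f+W)\ge0$ outside a null set $Z\subset B$.

Choose open sets $U_j$ with $Z\subset U_j\subset B$ and $|U_j|\le4^{-j}$. Cover the transversal points
in $B$ by non-degenerate compact arcs $\Gamma_j$ of Lipschitz graphs, lying in a fixed bounded set. Put
$$\mu=\sum_j\mathbf 1_{U_j}\,dz+\sum_jc_j\,\mathcal H^1|_{\Gamma_j} .$$
The first sum has its density in $L^2$, and each term of the second sum has a continuous potential.
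So, if the numbers $c_j>0$ decay fast enough, $\mu$ is finite and its logarithmic potential $V$ is
continuous. We have $\Delta V=\mu$ and, with an absolute constant $C$,
$$\fint_{B(z,r)}V-V(z)\ \ge\ \frac1C\,\mu\big(B(z,r/2)\big).$$
At points of $Z$, the right hand side divided by $r^2$ tends to $\infty$. At transversal points it is
bounded from below by a positive multiple of $r$, which dominates the error in Proposition
\ref{first}.

Let $\epsilon>0$. Together with Proposition \ref{upper}, this shows that the upper semi-continuous
function $\Psi=f+W+\epsilon V+\epsilon|z|^2$ satisfies $\bar\Delta\Psi>0$ at every point of $B$. Hence
no harmonic function can touch $\Psi$ from above, and $\Psi$ is subharmonic. Thus
$\Delta f+2\kappa f^2+\epsilon\mu+4\epsilon\ge0$, and we let $\epsilon\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{disc}}
In view of Lemma \ref{mono}, only \eqref{bol} remains to be shown. Let $b\in\R^2$. Locally there is a
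holomorphic coordinate $\zeta$ with $|d\zeta/dz|^2=e^{-\langle b,z\rangle}$. In this coordinate $u$ is a
minimal map with area density $fe^{\langle b,z\rangle}$. We apply Lemma \ref{priv} to it and return to the
coordinate $z$:
$$\Delta f+2\langle b,\nabla f\rangle+|b|^2f\ \ge\ -2\kappa f^2 .$$
Denote mollification by the index $\epsilon$, and put $\tilde f=f_\epsilon+\delta$ for some $\delta>0$.
Near $\bar J$, the smooth positive function $\tilde f$ satisfies the same inequalities with right hand
side $-2\kappa(f^2)_\epsilon$. Choosing $b=-\nabla\tilde f/\tilde f$ at a given point, we get
$$\Delta\log\tilde f\ \ge\ -2\kappa\,(f^2)_\epsilon/\tilde f .$$
Hence the Gaussian curvature $\tilde K$ of the metric $\tilde f\,|dz|^2$ satisfies
$$\limsup_{\epsilon\to0}\int_J(\tilde K-\kappa)^+\tilde f\ \le\
|\kappa|\int_J\Big|\frac{f^2}{f+\delta}-f-\delta\Big|\ \le\ 2|\kappa|\,\delta\,|J| .$$
Alexandrov's isoperimetric inequality, \cite[Section 2.2]{BZ}, states that a smooth Riemannian disc with
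area $A$, boundary length $L$ and curvature $\tilde K$ satisfies
$$L^2\ge4\pi A-\kappa A^2-2A\int(\tilde K-\kappa)^+dA .$$
We apply it to $(\bar J,\tilde f\,|dz|^2)$ and let first $\epsilon$ and then $\delta$ go to $0$. The
areas converge to $\int_Jf$. Since $f$ is locally bounded and upper semi-continuous, the upper limit of
the boundary lengths is at most $\int_{\partial J}\sqrt f$. This proves \eqref{bol}, and with it Theorem
\ref{disc} and Theorem \ref{main}. \qed

\end{document}
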